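\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\bP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}
\newcommand\cC{\mathcal{C}}
\newcommand\cK{\mathcal{K}}
\newcommand\cB{\mathcal{B}}
\newcommand\cJ{\mathcal{J}}
\newcommand\bff{\mathbf{f}}
\newcommand\bfg{\mathbf{g}}
\newcommand\bfx{\mathbf{x}}
\newcommand\PBP{\mathsf{PBP}}
\DeclareMathOperator\lsin{sl}
\DeclareMathOperator\tp{tp}
\DeclareMathOperator\hol{hol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Set theory and meromorphic functions]{Set theory, definability, and meromorphic functions on Stein manifolds}
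\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how much of a Stein manifold is visible in the first-order theory of its field of meromorphic functions, taken in the pure language of rings. By a theorem of Iss'sa, the isomorphism type of the field determines the manifold up to complex conjugation. We show that whether the theory of the field suffices is independent of ZFC, in every dimension. Under V=L the theory determines the manifold, and the type of a meromorphic function determines the function up to a change of variables. If all projective sets have the Baire property, then both statements fail. The main step is a theorem of ZFC: one parameter-free $\forall\exists$ formula picks out the holomorphic functions from the meromorphic ones on every Stein manifold. It also follows that each Stein manifold is characterized by one $L_{\omega_1\omega}$ sentence about its field, and by one first-order formula with a single complex parameter.
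\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the first-order theory of the field $\cM(X)$ of meromorphic functions on a Stein manifold $X$. Iss'sa~\cite{Isssa} proved that $X$ can be recovered from this field. His proof finds the ring $\cO(X)$ of holomorphic functions by quantifying over valuations, which first-order logic cannot do. Two questions remain: is $\cO(X)$ definable in $\cM(X)$, and do elementarily equivalent fields come from the same manifold? To our knowledge, both were open even for domains in $\C$. We answer the first question positively, and we prove that the answer to the second is independent of ZFC.

All Stein manifolds below are connected and of positive dimension. They include the noncompact Riemann surfaces, the domains of holomorphy in $\C^n$, and the smooth affine varieties. We regard $\cM(X)$ as a structure in the language $\{+,\times,0,1\}$. In particular, there are no symbols for complex numbers, coordinates, or places. A relation is \emph{uniformly definable} if one parameter-free formula defines it in $\cM(X)$ for every Stein manifold $X$.

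The language cannot distinguish $i$ from $-i$, so we must allow for complex conjugation. Let $\bff$ and $\bfg$ be finite tuples of the same length from $\cM(X)$ and $\cM(Y)$. We call $(X,\bff)$ and $(Y,\bfg)$ \emph{equivalent} if there is a bijection $\phi\colon Y\to X$ which is either holomorphic with $\bfg=\bff\circ\phi$, or antiholomorphic with $\bfg=\overline{\bff\circ\phi}$. Such a map induces a field isomorphism $\cM(X)\to\cM(Y)$ sending $\bff$ to $\bfg$. When the tuples are empty, we say that $X$ and $Y$ are equivalent.

Two hypotheses beyond ZFC will appear. One is the axiom of constructibility V=L. We use it only through its consequence that $2^\N$ has a well-ordering definable without parameters in second-order arithmetic; see~\cite{Moschovakis}. The other, written $\PBP$, says that all projective sets of reals have the Baire property. Hanson, Koberda, de la Nuez Gonz\'alez and Rosendal~\cite{HKNR} showed that under V=L a connected boundaryless manifold is determined by the theory of its homeomorphism group, as Rubin had conjectured, and that this fails under $\PBP$. Their idea is to make the group define, inside a copy of second-order arithmetic, the set of real codes for the manifold. A definable well-ordering then singles out one code, while Baire category can prevent any such choice. We carry this idea over to fields.

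\begin{thm}\label{thm:vl}
Assume V=L. For Stein manifolds $X$ and $Y$, the fields $\cM(X)$ and $\cM(Y)$ are elementarily equivalent if and only if $X$ and $Y$ are equivalent.
\end{thm}

In the other direction:

\begin{thm}\label{thm:pbp}
Assume $\PBP$, and let $n\geqslant 1$. There are continuum many domains of holomorphy in $\C^n$ whose fields of meromorphic functions are elementarily equivalent and pairwise non-isomorphic.
\end{thm}

If ZFC is consistent, then it remains so after adding V=L, by G\"odel, or $\PBP$, by Shelah~\cite{Shelah}. Hence:

\begin{cor}
Fix $n\geqslant 1$. If ZFC is consistent, then it does not decide whether $n$--dimensional Stein manifolds with elementarily equivalent fields of meromorphic functions must be equivalent.
\end{cor}

The same division occurs inside a single field. Write $\tp(\bff)$ for the set of parameter-free formulae satisfied by $\bff$.

\begin{thm}\label{thm:vl-type}
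Assume V=L, and let $X$ be a Stein manifold. Tuples $\bff$ and $\bfg$ from $\cM(X)$ have the same type if and only if $(X,\bff)$ and $(X,\bfg)$ are equivalent.
\end{thm}

\begin{thm}\label{thm:pbp-type}
Assume $\PBP$, and let $n\geqslant 1$. There are $f,g\in\cM(\C^n)$ such that $\tp(f)=\tp(g)$, although no automorphism of the field $\cM(\C^n)$ sends $f$ to $g$.
\end{thm}

No extra axioms are needed once we allow countable conjunctions, or one complex number.

\begin{thm}\label{thm:infinitary}
Let $X$ be a Stein manifold, and let $Y$ range over Stein manifolds.
\begin{enumerate}
\item For each tuple $\bff$ from $\cM(X)$, possibly empty, there is an $L_{\omega_1\omega}$ formula $\psi(\bfx)$ such that $\cM(Y)\models\psi(\bfg)$ exactly when $(Y,\bfg)$ is equivalent to $(X,\bff)$.
\item There are a first-order formula $\theta(x)$ and a number $c\in\C$ such that $\cM(Y)\models\theta(c)$ exactly when $Y$ is biholomorphic to $X$.
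\item For each $n\geqslant1$, there is a first-order sentence which holds in $\cM(Y)$ exactly when $Y$ is biholomorphic to $\C^n$.
\end{enumerate}
\end{thm}

For homeomorphism groups, the passage from algebra to geometry starts from Rubin's first-order reconstruction theorem. No counterpart was available for $\cM(X)$, and supplying one is our main task.

\begin{thm}\label{thm:def}
There is a parameter-free $\forall\exists$ formula that defines $\cO(X)$ in $\cM(X)$ for every Stein manifold $X$. Moreover, the subsets $\N\subseteq\R\subseteq\C$ of $\cM(X)$ are uniformly definable. In particular, every $\cM(X)$ interprets true second-order arithmetic, and has an undecidable theory.
\end{thm}

The closest earlier work is about rings. R.~Robinson~\cite{Robinson} proved that the ring of entire functions is undecidable. Becker, Henson and Rubel~\cite{BHR} studied the theory of $\cO(X)$ as a conformal invariant of plane domains. The interpretation of analysis in these rings, and the dependence of the ring version of our problem on set theory, go back to their paper. Huuskonen~\cite{Huuskonen} showed that the constants are definable in $\cO(X)$ for every plane domain. The use of V=L to recover a countable structure from its second-order theory is older than~\cite{HKNR} as well; see Ajtai~\cite{Ajtai}.

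Since a fraction field is interpretable in its ring, negative statements such as Theorem~\ref{thm:pbp} pass from rings to fields. Positive statements do not, because the arguments for rings rest on divisibility, which is trivial in a field. Work on meromorphic functions in characteristic zero has therefore added a predicate for a place to the language. With such a predicate, Pheidas and Vidaux~\cite{PV} define $\Z$ existentially in $\cM(\C^n)$ for $n\geqslant 2$; see that paper and~\cite{PZ} for the history. Theorem~\ref{thm:def} needs no additional symbols. Our formula is not existential, so we claim nothing about Hilbert's tenth problem. We also do not treat singular Stein spaces.

\section{Analytic preliminaries and the definition of holomorphy}

In this section we prove the first assertion of Theorem~\ref{thm:def}. Detecting the parity of a valuation by an equation is a device that goes back to J.~Robinson~\cite{JRobinson}, and twists of constant elliptic curves were brought into the subject by Denef~\cite{Denef}. We will use a twisted curve which has meromorphic points over $\C$ but no points over $\C(z)$.

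\subsection{Stein manifolds and normal families}

Let $X$ be a Stein manifold. We write $Z(f)$ for the zero set of $f\in\cO(X)$. The following facts are standard; see~\cite{GR,Hormander}.
\begin{enumerate}
\item[(S1)] The field $\cM(X)$ is the fraction field of $\cO(X)$.
\item[(S2)] A surjection of coherent sheaves on $X$ is surjective on global sections. Thus a function which lies locally in the ideal generated by $f_1,\ldots,f_m\in\cO(X)$ lies in it globally. In particular, functions with no common zero generate the unit ideal.
\item[(S3)] The values and differentials of a holomorphic function may be prescribed freely on a closed discrete subset of $X$.
\item[(S4)] There is a proper holomorphic embedding of $X$ into some $\C^m$.
\end{enumerate}
We also use the theorems of Montel and Hurwitz, in the following form~\cite{Kobayashi}.
\begin{enumerate}
\item[(M)] Let $a\neq b$ be complex numbers. Any sequence of holomorphic functions on a connected complex manifold which omit $a$ and $b$ has a subsequence converging locally uniformly as maps to $\bP^1$. The limit either omits $a,b,\infty$, or is constantly equal to one of them.
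\end{enumerate}
It follows that there is a constant $C$, depending only on $a$ and $b$, such that
\begin{equation}\label{eq:landau}
|u'(0)|\leqslant C\big(1+|u(0)|^2\big)
\end{equation}
for each holomorphic function $u$ on the unit disc that omits $a$ and $b$.

For $p\in X$, the lowest degree in the Taylor series at $p$ extends to a valuation $v_p\colon\cM(X)^\times\to\Z$. If $f\in\cM(X)$ is not holomorphic, then $v_p(f)<0$ for some $p$. Indeed, the polar set of $f$ is a hypersurface and its indeterminacy set has codimension at least two, so there is a point at which $1/f$ is holomorphic and vanishes.

Finally, let $\lsin$ denote the lemniscatic sine~\cite[\S22.8]{WW}. It is an odd meromorphic function on $\C$, with $\lsin(0)=0$ and $\lsin'(0)=1$, and it satisfies
\[
\lsin^4+(\lsin')^2=1,\qquad \lsin(u+\varpi)=-\lsin(u),
\]
where $\varpi=2\int_0^1(1-x^4)^{-1/2}\,dx$.

\subsection{An equation that excludes poles of odd order}

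Consider the existential formula
\[
\eta(h)\colon\qquad \exists t\,\exists w\;\big(h^2t^4+(1-h)w^2=1\big).
\]

\begin{lem}\label{lem:eta}
Let $h\in\cM(X)$.
\begin{enumerate}
\item If $h$ is holomorphic, then $\eta(h)$ holds.
\item If $v_p(h)$ is odd and negative for some $p\in X$, then $\eta(h)$ fails.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\zeta\mapsto\sin^2\zeta$ identifies $\C$ with the quotient of $\C$ by the transformations $\zeta\mapsto\pm\zeta+k\pi$, $k\in\Z$. So every even $\pi$--periodic meromorphic function of $\zeta$ is a meromorphic function of $\sin^2\zeta$. In particular, there are $T,W\in\cM(\C)$ with
\[
T(\sin^2\zeta)=\frac{\lsin(\varpi\zeta/\pi)}{\sin\zeta},\qquad
W(\sin^2\zeta)=\frac{\lsin'(\varpi\zeta/\pi)}{\cos\zeta}.
\]
The differential equation of $\lsin$ becomes
\[
z^2T(z)^4+(1-z)W(z)^2=1.
\]
If $h$ is nonconstant, then $t=T\circ h$ and $w=W\circ h$ are meromorphic on $X$ and witness $\eta(h)$. If $h$ is a nonzero constant, take $t=h^{-1/2}$ and $w=0$. If $h=0$, take $t=0$ and $w=1$.

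(2) Put $v=v_p$, and let $t,w\in\cM(X)$. Since $v(1-h)=v(h)$, the element $(1-h)w^2$ is zero or has odd valuation. If $t\neq0$, then $v(h^2t^4)\equiv 2\pmod 4$. Hence $1-h^2t^4$ is nonzero, and its valuation $\min\{0,v(h^2t^4)\}$ is even. The same conclusion holds for $t=0$. Therefore $(1-h)w^2\neq 1-h^2t^4$.
\end{proof}

The lemma says nothing about poles of even order. To detect those, we multiply by test functions that vanish to first order. We need a definable supply of test functions without indeterminacy points, and the curve $x^4+y^2=1$ provides it.

\begin{lem}\label{lem:test}
Suppose $d,e\in\cM(X)$ satisfy $d^4+e^2=1$. Then there is an $s\in\cO(X)$ such that $ds$ and $d(1-ds)$ are holomorphic.
\end{lem}

\begin{proof}
We may assume $d\neq 0$, since otherwise $s=0$ works. The closure $E$ of
\[
\{[1:x:y:x^2]\mid x^4+y^2=1\}\subseteq\bP^3
\]
is a smooth curve of genus one. The map $[1:d:e:d^2]$ takes values in $E$, and is holomorphic away from an analytic set $I\subseteq X$ of codimension at least two. For a coordinate ball $B$, the set $B\setminus I$ is simply connected. So the map lifts on $B\setminus I$ to the universal cover $\C$ of $E$, and the lift extends to $B$ by the Hartogs extension theorem. Composing with $x\colon E\to\bP^1$ shows that $d$ is a holomorphic map $X\to\bP^1$.

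Let $\cJ_0$ be the sheaf of holomorphic germs $u$ with $u/d$ holomorphic, and let $\cJ_\infty$ be the sheaf of holomorphic germs $r$ with $dr$ holomorphic. Near each point of $X$, one of $d$ and $1/d$ is holomorphic. Hence both sheaves are locally principal ideals, and at each point one of them is the unit ideal. By (S2), we can write $1=u+r$ for global sections $u$ of $\cJ_0$ and $r$ of $\cJ_\infty$. Set $s=u/d$. Then $s$, $ds=u$ and $d(1-ds)=dr$ are holomorphic.
\end{proof}

\subsection{The defining formula}

Let $\hol(f)$ be the formula
\[
\begin{split}
\forall d\,\forall e\;\Big(d^4+e^2=1\to\exists r\,\exists s\;\big(&r+ds=1\wedge\eta(rf^2)\wedge\eta(drf^2)\\
&\wedge\eta(sf^2)\wedge\eta(dsf^2)\big)\Big).
\end{split}
\]
Its prenex form is $\forall\exists$.

\begin{prop}\label{prop:hol}
For every Stein manifold $X$ and every $f\in\cM(X)$, we have $\cM(X)\models\hol(f)$ if and only if $f\in\cO(X)$.
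\end{prop}

\begin{proof}
Suppose that $f$ is holomorphic and that $d^4+e^2=1$. Choose $s$ as in Lemma~\ref{lem:test}, and put $r=1-ds$. All four arguments of $\eta$ are holomorphic, so $\hol(f)$ follows from Lemma~\ref{lem:eta}(1).

Now suppose that $f$ is not holomorphic, and choose $p$ with $v_p(f)<0$. By (S3), there is a $u\in\cO(X)$ with $v_p(u)=1$. Let $d=\lsin\circ\, u$ and $e=\lsin'\circ\, u$, so that $d^4+e^2=1$ and $v_p(d)=1$. If $r+ds=1$, then one of $r$ and $ds$ is nonzero with valuation at most $0$. Hence some $q\in\{r,s\}$ is nonzero with $v_p(q)\leqslant0$. It follows that
\[
v_p(qf^2)\leqslant-2,\qquad v_p(dqf^2)=v_p(qf^2)+1\leqslant-1.
\]
One of these two negative integers is odd. By Lemma~\ref{lem:eta}(2), one of $\eta(qf^2)$ and $\eta(dqf^2)$ fails, and so does $\hol(f)$.
\end{proof}

\section{Second-order arithmetic and codes for manifolds}

By Proposition~\ref{prop:hol}, formulae may now quantify over $\cO(X)$. We use this to define $\N$, $\C$ and $\R$, and then the set of codes for $X$. For plane domains, the definability of $\C$ in $\cO(X)$ is Huuskonen's theorem~\cite{Huuskonen}. We give a proof that works on all Stein manifolds at once.

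\subsection{Zero sets}

By (S2), the statement that finitely many given holomorphic functions have a common zero is first-order. So is the containment $Z(a)\subseteq Z(g)$, since it is equivalent to
\[
\forall b\in\cO(X)\;\big(Z(g)\cap Z(b)=\varnothing\to Z(a)\cap Z(b)=\varnothing\big).
\]
For the nontrivial implication, if $a(p)=0\neq g(p)$, then $b=g-g(p)$ violates the displayed condition.

For $g,h\in\cO(X)$, put
\[
D(g,h)=\{c\in h(X)\mid Z(h-c)\subseteq Z(g)\}.
\]

\begin{lem}\label{lem:discrete}
If $g\neq0$ and $h$ is nonconstant, then $D(g,h)$ has no accumulation point in $h(X)$.
\end{lem}

\begin{proof}
Let $c_0=h(p)$. Choose a holomorphic disc centered at $p$ on which neither $g$ nor $h-c_0$ vanishes identically. After shrinking it, we may assume that $g$ has no zero on the punctured disc. By the open mapping theorem, every $c\neq c_0$ close to $c_0$ is a value of $h$ on the punctured disc. Such a $c$ is not in $D(g,h)$.
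\end{proof}

\subsection{Finite sets of constants}

For $g,h\in\cO(X)$, let $\Sigma(g,h)$ be the set of all $f\in\cO(X)$ such that:
\begin{enumerate}
\item[(a)] the functions $f+1$ and $f+2$ have no zeros;
\item[(b)] the sets $Z(h-f)$ and $Z(h-f-1)$ are nonempty and contained in $Z(g)$.
\end{enumerate}
The relation $f\in\Sigma(g,h)$ is uniformly definable. Condition (a) confines $f$ to a normal family. If $h$ oscillates fast enough, then (b) forces $f$ to be constant.

\begin{lem}\label{lem:finite}
For every nonempty finite $S\subseteq(0,1]$, there are $g,h\in\cO(X)$ with $g\neq0$, $Z(h)\neq\varnothing$ and $\Sigma(g,h)=S$.
\end{lem}

\begin{proof}
Let $A=(S-1)\cup S\cup(S+1)$, and note that $-1,-2\notin A$. Fix a metric $\rho$ inducing the compact-open topology on $\cO(X)$, and an increasing exhaustion $(L_j)_{j\geqslant1}$ of $X$ by compact sets. Let $\cK_j$ be the set of functions that satisfy (a) and take a value in $A$ somewhere on $L_j$. By (M), the set $\cK_j$ is compact in $\cO(X)$. Since $X$ is noncompact, we may also fix a locally finite sequence $V_0,V_1,\ldots$ of disjoint nonempty open sets.

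We claim that for each $j\geqslant1$ there is a nonempty finite family $\cB_j$ of coordinate balls in $V_j$, with distinct centers, such that
\begin{equation}\label{eq:net}
\big(f\in\cK_j\text{ and } f(B)\cap A\neq\varnothing\text{ for all }B\in\cB_j\big)\ \Longrightarrow\ \rho(f,A)<1/j.
\end{equation}
Here $A$ is viewed as a set of constant functions. Choose coordinate balls $B_1,B_2,\ldots$ with distinct centers and with compact closures in $V_j$, so that each nonempty open subset of $V_j$ contains one of the closures. Suppose that no initial segment of this sequence satisfies~\eqref{eq:net}. By compactness, there is then an $f\in\cK_j$ with $\rho(f,A)\geqslant1/j$ that takes a value in $A$ on every $\overline{B_k}$. Thus $\prod_{c\in A}(f-c)$ vanishes on a dense subset of $V_j$, and so $f$ is a constant in $A$. This contradiction proves the claim.

For $B\in\cB_j$, fix a holomorphic embedding $\phi_B$ of the unit disc into $B$ that sends $0$ to the center. As $\cK_j$ is compact, there is a number $M_B$ bounding $|f(\phi_B(0))|$ and $|(f\circ\phi_B)'(0)|$ for all $f\in\cK_j$. The centers of all the balls in $\bigcup_j\cB_j$ form a closed discrete set. By (S3), there is an $h\in\cO(X)$ that takes every value of $S\cup(S+1)$ on $V_0$ and satisfies
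\[
h(\phi_B(0))=0,\qquad |(h\circ\phi_B)'(0)|>M_B+C(1+M_B^2)
\]
for all these balls $B$. Here $C$ is the constant of~\eqref{eq:landau} for the values $0$ and $1$. Applying~\eqref{eq:landau} to $(h-f)\circ\phi_B$ gives
\begin{equation}\label{eq:hit}
\text{for $f\in\cK_j$ and $B\in\cB_j$, the function $h-f$ takes the value $0$ or $1$ on $B$.}
\end{equation}

Set $g=\prod_{c\in S}(h-c)(h-c-1)$. Then $g\neq0$ and $S\subseteq\Sigma(g,h)$. Conversely, let $f\in\Sigma(g,h)$. At any point where $h-f$ equals $0$ or $1$, the value of $h$ lies in $S\cup(S+1)$, and so the value of $f$ lies in $A$. Such a point exists by (b), whence $f\in\cK_j$ for all large $j$. Now~\eqref{eq:hit} and~\eqref{eq:net} give $\rho(f,A)<1/j$ for all large $j$, so $f$ is constant. By (b) again, both $f$ and $f+1$ belong to $S\cup(S+1)\subseteq(0,2]$. Therefore $f\in(0,1]$, and so $f\in S$.
\end{proof}

\subsection{Integers, constants, and reals}

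\begin{prop}\label{prop:numbers}
The sets $\N$, $\C$ and $\R$ are uniformly definable.
\end{prop}

\begin{proof}
We begin with an induction formula in the manner of R.~Robinson~\cite{Robinson}. Let $\nu(x)$ say that there are $g,h\in\cO(X)$, with $g\neq0$ and $Z(h)\neq\varnothing$, such that $1\in\Sigma(g,h)$ and
\[
\forall y\in\Sigma(g,h)\;\Big(y=x\ \vee\ \frac{y}{1+y}\in\Sigma(g,h)\Big).
\]
Lemma~\ref{lem:finite}, applied to $S=\{1,1/2,\ldots,1/n\}$, shows that $\nu(1/n)$ holds for every positive integer $n$. Suppose that $\nu(x)$ holds and that $x$ is not of this form. By induction, $\Sigma(g,h)$ contains every $1/n$. Then so does $D(g,h)$, and $h$ is nonconstant. Since $0\in h(X)$, this contradicts Lemma~\ref{lem:discrete}. Thus $\nu$ defines $\{1/n\mid n\geqslant1\}$. Consequently $\N$, $\Z$, $\Q$ and $\Q(i)$ are uniformly definable.

A nonconstant holomorphic function has open image, and therefore takes a value in $\Q(i)$. Hence $f\in\cO(X)$ is constant if and only if either $f\in\Q(i)$, or $Z(f-q)=\varnothing$ for all $q\in\Q(i)$. This defines $\C$. It follows that the relations $c\in h(X)$ and $c\in D(g,h)$ are uniformly definable.

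To define $\R$, we first check that there is a surjective $h\in\cO(X)$. Choose holomorphically embedded discs $\phi_j$ whose centers are distinct and form a closed discrete set. By (S3), there is an $h_0\in\cO(X)$ with $h_0(\phi_j(0))=0$ and $(h_0\circ\phi_j)'(0)=j$ for all $j$. By~\eqref{eq:landau}, it omits at most one value. The polynomial $z^3-3z$ takes each value at two or more distinct points, so $h=h_0^3-3h_0$ is surjective.

We claim that $c\in\C\setminus\Q$ is real if and only if there are $g,h\in\cO(X)$, with $g\neq0$ and $h(X)=\C$, such that:
\begin{enumerate}
\item every $a\in D(g,h)$ is nonzero and satisfies $c-1/a\in\Q$;
\item for each integer $n\geqslant1$, some $a\in D(g,h)$ satisfies $n(c-1/a)\notin\Z$.
\end{enumerate}
These conditions make $D(g,h)$ infinite. It is then unbounded by Lemma~\ref{lem:discrete}, and so $c$ is a limit of rational numbers. Conversely, let $c$ be real and irrational, and choose distinct rationals $q_k\to c$. Let $G$ be an entire function whose zeros are exactly the numbers $1/(c-q_k)$. Take $h$ surjective and $g=G\circ h$. Then $D(g,h)=Z(G)$, so (1) holds. Condition (2) holds because the closed set $\frac1n\Z$ does not contain $c$. The claim gives a uniform definition of $\R$.
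\end{proof}

The order on $\R$ is definable through squares. We identify each $r\subseteq\N$ with the real number $\sum_{k\in r}2\cdot3^{-k-1}$. The set of these numbers and the relation $k\in r$ are definable in $(\R,+,\times,\N)$. Thus every $\cM(X)$ interprets the standard model of second-order arithmetic, by formulae independent of $X$. Together with Propositions~\ref{prop:hol} and~\ref{prop:numbers}, this proves Theorem~\ref{thm:def}.

\subsection{Codes}

For each $m\geqslant1$, fix a recursive list $(U_k)_{k\in\N}$ of the open balls in $\R^{2m}=\C^m$ with rational center and radius. The \emph{code} of a closed set $P\subseteq\C^m$ is $\{k\mid P\cap U_k\neq\varnothing\}$. It determines $P$.

Let $\bff=(f_1,\ldots,f_\ell)$ be a tuple from $\cM(X)$, where $0\leqslant 2\ell\leqslant m$. A proper holomorphic embedding $F=(F_1,\ldots,F_m)\colon X\to\C^m$ is \emph{adapted} to $\bff$ if
\[
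F_{2j}\neq0\quad\text{and}\quad f_j=F_{2j-1}/F_{2j}\qquad\text{for }1\leqslant j\leqslant\ell.
\]
Let $\cC_m(X,\bff)\subseteq2^\N$ consist of the codes of the sets $F(X)$ and of their complex conjugates, as $F$ ranges over the adapted embeddings into $\C^m$. This set plays the part of the sets of codes and marked codes in~\cite{HKNR}.

\begin{lem}\label{lem:codes}
The set $\cC_m(X,\bff)$ is nonempty for all large $m$. If $(X,\bff)$ and $(Y,\bfg)$ are equivalent, then $\cC_m(X,\bff)=\cC_m(Y,\bfg)$. If they are not, then these sets are disjoint.
\end{lem}

\begin{proof}
By (S1), write each $f_j$ as a quotient of holomorphic functions. List the numerators and denominators, and append an embedding given by (S4) and any number of zero coordinates. The result is an adapted embedding.

An equivalence $\phi\colon Y\to X$ turns an adapted embedding $F$ of $X$ into the adapted embedding $F\circ\phi$ or $\overline{F\circ\phi}$ of $Y$. The second assertion follows by symmetry. For the third, a common code yields adapted embeddings $F$ and $G$ such that $G(Y)$ is $F(X)$ or its conjugate. In the first case $F^{-1}\circ G$ is an equivalence, and in the second $F^{-1}\circ\overline{G}$ is.
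\end{proof}

\begin{lem}\label{lem:codes-def}
For each $m$ and $\ell$ as above, there is a formula $\gamma_m(r,\iota,\bfx)$ with the following property. For every Stein manifold $X$, we have $\cM(X)\models\gamma_m(r,\iota,\bff)$ if and only if there is an embedding $F\colon X\to\C^m$ adapted to $\bff$ such that either $\iota=i$ and $r$ is the code of $F(X)$, or $\iota=-i$ and $r$ is the code of the conjugate of $F(X)$. In particular, $\exists\iota\,\gamma_m(r,\iota,\bff)$ defines $\cC_m(X,\bff)$.
\end{lem}

\begin{proof}
Let $F\in\cO(X)^m$. For $c\in\C^m$, let $I_c\subseteq\cO(X)$ be the ideal generated by the functions $F_j-c_j$. By (S2), we have $c\in F(X)$ if and only if $1\notin I_c$. So the image of a tuple of holomorphic functions is uniformly definable from the tuple.

Next, $F$ is an injective immersion if and only if
\[
\forall c\in\C^m\ \forall g\in\cO(X)\ \exists\lambda\in\C\quad g-\lambda\in I_c.
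\]
Indeed, if $F$ is an injective immersion and $c=F(p)$, then the $F_j-c_j$ generate the maximal ideal at $p$ and the unit ideal elsewhere, so $g-g(p)\in I_c$ by (S2). For $c\notin F(X)$ there is nothing to check. Conversely, the condition implies that every $g$ is constant on each fiber of $F$, and that its differential at each point lies in the span of the differentials of the $F_j$. By (S3), the map $F$ is then an injective immersion.

A closed noncompact subset of $X$ contains an infinite closed discrete set, and so carries an unbounded function from $\cO(X)$. Thus $F$ is proper if and only if every $g\in\cO(X)$ is bounded on the preimage of every closed ball. This is a first-order statement about the images of the tuples $(F,g)$, because the absolute value on $\C$ is definable from $\R$.

It follows that being an embedding adapted to $\bff$ is first-order. Let $\gamma_m(r,\iota,\bfx)$ say that $\iota^2=-1$, that $r\in2^\N$, and that there is an embedding $F$ adapted to $\bfx$ for which
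\[
\forall k\in\N\ \Big(k\in r\leftrightarrow\exists a,b\in\R^m\ \big((a,b)\in U_k\wedge a+\iota b\in F(X)\big)\Big).\qedhere
\]
\end{proof}

We recover Iss'sa's theorem for manifolds, in the form that we will need.

\begin{cor}\label{cor:isssa}
If a field isomorphism $\cM(X)\to\cM(Y)$ sends $\bff$ to $\bfg$, then $(X,\bff)$ and $(Y,\bfg)$ are equivalent.
\end{cor}

\begin{proof}
The isomorphism preserves $\R$ by Proposition~\ref{prop:numbers}, and hence fixes it pointwise. By Lemma~\ref{lem:codes-def}, we get $\cC_m(X,\bff)=\cC_m(Y,\bfg)$ for all $m\geqslant\max\{1,2\ell\}$. Now apply Lemma~\ref{lem:codes}.
\end{proof}

\section{Constructibility and the least code}

We can now apply the selection argument of~\cite{HKNR}. Theorem~\ref{thm:vl} is the case of empty tuples in the next statement, and Theorem~\ref{thm:vl-type} is the case $X=Y$.

\begin{thm}
Assume V=L. If $\bff$ satisfies the same first-order formulae in $\cM(X)$ as $\bfg$ does in $\cM(Y)$, then $(X,\bff)$ and $(Y,\bfg)$ are equivalent, and conversely.
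\end{thm}

\begin{proof}
The converse holds because an equivalence induces a field isomorphism. For the main implication, choose $m$ so that $\cC_m(X,\bff)$ and $\cC_m(Y,\bfg)$ are nonempty. Let $\prec$ be a well-ordering of $2^\N$ that is definable without parameters in second-order arithmetic. Both fields interpret the standard model of second-order arithmetic, so a single formula defines $\prec$ in each of them. By Lemma~\ref{lem:codes-def}, for each $k\in\N$ there is a formula $\chi_k(\bfx)$ in the language of rings expressing that $k$ belongs to the $\prec$--least $r$ with $\exists\iota\,\gamma_m(r,\iota,\bfx)$.

By hypothesis, $\cM(X)\models\chi_k(\bff)$ if and only if $\cM(Y)\models\chi_k(\bfg)$. As this holds for all $k$, the sets $\cC_m(X,\bff)$ and $\cC_m(Y,\bfg)$ have the same least element. Lemma~\ref{lem:codes} finishes the proof.
\end{proof}

\section{Infinitary formulae and complex parameters}

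In this section we work in ZFC. There need no longer be a distinguished code, but a countable conjunction or a parameter can name an arbitrary one.

\begin{proof}[Proof of Theorem~\ref{thm:infinitary}]
(1) Choose $m$ and $r_0\in\cC_m(X,\bff)$. Let $\psi(\bfx)$ be
\[
\exists r\,\exists\iota\;\Big(\gamma_m(r,\iota,\bfx)\wedge\bigwedge_{k\in r_0}k\in r\wedge\bigwedge_{k\in\N\setminus r_0}k\notin r\Big).
\]
Then $\cM(Y)\models\psi(\bfg)$ if and only if $r_0\in\cC_m(Y,\bfg)$. By Lemma~\ref{lem:codes}, this happens exactly when $(Y,\bfg)$ is equivalent to $(X,\bff)$.

(2) Fix a proper holomorphic embedding $F\colon X\to\C^m$, and let $r_0\in\R$ be the code of its image. Put $c=r_0+i$, and let $\theta(x)$ be
\[
\exists r\,\exists\iota\;\big(x=r+\iota\wedge\gamma_m(r,\iota)\big).
\]
Since $r$ must be real and $\iota$ must be $\pm i$, the only possible witnesses for $\theta(c)$ are $r=r_0$ and $\iota=i$. So $\cM(Y)\models\theta(c)$ if and only if $Y$ has a proper holomorphic embedding with image $F(X)$, that is, if and only if $Y$ is biholomorphic to $X$.

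(3) The code of $\C^n$, as a closed subset of itself, is $\N$. The sentence $\exists r\,\exists\iota\,(\gamma_n(r,\iota)\wedge\forall k\in\N\ k\in r)$ is as required.
\end{proof}

\section{The Baire property and the failure of rigidity}

We now prove Theorems~\ref{thm:pbp} and~\ref{thm:pbp-type}, following the category argument of~\cite{HKNR}. That conformal equivalence of plane domains has no Borel complete invariants in $\R$ is well known; see Hjorth and Kechris~\cite{HK}. We use a family on which the obstruction is the shift.

Fix $n\geqslant1$. For $\alpha\in2^\Z$, let $S_\alpha=\{k\in\Z\mid\alpha(k)=1\}$, and put
\[
X_\alpha=(\C\setminus S_\alpha)\times\C^{n-1},\qquad
f_\alpha=\sum_{k\in S_\alpha}\frac1{(z_1-k)^2}\in\cM(\C^n).
\]
Then $X_\alpha$ is a domain of holomorphy, and it is the complement of the polar set of $f_\alpha$. If $\beta$ is a shift of $\alpha$, then a translation makes $X_\alpha$ equivalent to $X_\beta$, and $(\C^n,f_\alpha)$ equivalent to $(\C^n,f_\beta)$. Let $\Gamma\subseteq2^\Z$ be the comeager set of those $\alpha$ for which $S_\alpha$ is infinite.

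\begin{lem}\label{lem:countable}
For each $\alpha\in\Gamma$, there are only countably many $\beta\in\Gamma$ such that $X_\beta$ is equivalent to $X_\alpha$.
\end{lem}

\begin{proof}
Since $X_\alpha$ is invariant under conjugation, an equivalence yields a biholomorphism $\Phi\colon X_\alpha\to X_\beta$. By Picard's theorem, the first coordinates of $\Phi$ and $\Phi^{-1}$ depend only on $z_1$. So $\Phi$ induces a biholomorphism $\phi\colon\C\setminus S_\alpha\to\C\setminus S_\beta$. An injective holomorphic function has no essential isolated singularity. Hence $\phi$ extends meromorphically across $S_\alpha$, and then across $\infty$, to a M\"obius transformation. This transformation carries $S_\alpha\cup\{\infty\}$ onto $S_\beta\cup\{\infty\}$. It is determined by the images of three fixed points of $S_\alpha$, and these images lie in the countable set $\Z\cup\{\infty\}$.
\end{proof}

\begin{lem}\label{lem:projective}
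For every sentence $\sigma$ and every formula $\tau(x)$ in the language of rings, the sets
\[
\{\alpha\in2^\Z\mid\cM(X_\alpha)\models\sigma\}\quad\text{and}\quad
\{\alpha\in2^\Z\mid\cM(\C^n)\models\tau(f_\alpha)\}
\]
are projective.
\end{lem}

\begin{proof}
Let $\Omega=(\C\setminus\Z)\times\C^{n-1}$. Restriction identifies each $\cO(X_\alpha)$ with a subring of the Polish ring $\cO(\Omega)$. A function $f\in\cO(\Omega)$ lies in this subring if and only if
\[
\oint_{|z_1-k|=1/2}(z_1-k)^j f(z_1,z')\,dz_1=0
\]
for all $k\in\Z\setminus S_\alpha$, all $j\geqslant0$, and all $z'\in\C^{n-1}$. Therefore $\{(\alpha,f)\mid f\in\cO(X_\alpha)\}$ is closed in $2^\Z\times\cO(\Omega)$.

By (S1), we can translate $\sigma$ into a sentence about the ring $\cO(X_\alpha)$, independently of $\alpha$. Atomic formulae define closed subsets of the powers of $\cO(\Omega)$. Boolean operations preserve projective sets, and so does quantification over the sections of a closed set. This deals with the first set.

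For the second, write $f_\alpha=g_\alpha/\sin^2(\pi z_1)$. The map $\alpha\mapsto g_\alpha$ is continuous from $2^\Z$ to $\cO(\C^n)$. Translate $\tau$ into a formula about a numerator and a denominator in $\cO(\C^n)$, and argue in the same way.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:pbp} and~\ref{thm:pbp-type}]
Each of the countably many sets in Lemma~\ref{lem:projective} is invariant under the shift, and has the Baire property by $\PBP$. The shift on $2^\Z$ is topologically transitive, so each of these sets is meager or comeager~\cite[Theorem~8.46]{Kechris}. Hence there is a comeager set $\Gamma'\subseteq\Gamma$ on which neither the theory of $\cM(X_\alpha)$ nor the type of $f_\alpha$ in $\cM(\C^n)$ depends on $\alpha$.

The set $\Gamma'$ has the cardinality of the continuum. By Lemma~\ref{lem:countable}, it has a subset $\Gamma''$ of the same cardinality for which the domains $X_\alpha$, $\alpha\in\Gamma''$, are pairwise inequivalent. By Corollary~\ref{cor:isssa}, their fields are pairwise non-isomorphic. This proves Theorem~\ref{thm:pbp}.

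Finally, let $\alpha\neq\beta$ lie in $\Gamma''$, so that $\tp(f_\alpha)=\tp(f_\beta)$. If an automorphism of $\cM(\C^n)$ sent $f_\alpha$ to $f_\beta$, then Corollary~\ref{cor:isssa} would give an equivalence between $(\C^n,f_\alpha)$ and $(\C^n,f_\beta)$. It would match the polar sets, and so restrict to an equivalence between $X_\alpha$ and $X_\beta$. This contradiction proves Theorem~\ref{thm:pbp-type}.
\end{proof}

\end{document}
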